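\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[Extension theorems in every codimension]{Extension Theorems in Every Codimension over Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the extension operator of a smooth $n$-dimensional variety $S$ in $\F_q^d$. Assuming that each nonzero linear function has finitely many critical points on $S$, we prove the $L^\infty-L^{2d/n}$ estimate up to a factor $q^\varepsilon$. The codimension is arbitrary and the exponent $2d/n$ is best possible. Paraboloids satisfy the hypothesis, as do smooth complete intersections of nonlinear hypersurfaces transverse to infinity. As an application, we obtain the analogue for $\F_q[t]$ of Montgomery's mean value conjecture for Dirichlet polynomials, when the degrees are fixed and the characteristic exceeds them. The proof turns a bilinear exponential sum into an intersection number, which is estimated by means of the hard Lefschetz theorem.
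\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The extension problem asks for which $p$ and $r$ the map $f\mapsto(fd\sigma)^\vee$ is bounded from $L^p(S,d\sigma)$ to $L^r$, where $d\sigma$ is the surface measure on an $n$-dimensional surface $S$ in $d$-dimensional space. Plancherel's theorem rules out $r<2d/n$, even for bounded $f$. The central question is whether curved surfaces reach this threshold. For spheres and paraboloids in $\mathbb R^d$ this is Stein's restriction conjecture.

Mockenhaupt and Tao (\cite{MT04}) raised the question for varieties over finite fields. They settled it for the parabola and proved the Tomas-Stein range $r\ge\frac{2d+2}{d-1}$ for paraboloids. Iosevich and Koh (\cite{IK09}) counted additive quadruples and reached $\frac{2d^2}{d^2-2d+2}$ in even dimensions. The optimal exponent for $L^2$ data, $\frac{2d+4}{d}$, was later obtained for paraboloids in high even dimensions by Iosevich, Koh and Lewko (\cite{IKL}), and for spheres in all even dimensions by Pham and Xue (\cite{PX26}). Lewko (\cite{Le19}) used Kakeya estimates to pass the Tomas-Stein exponent in odd dimensions. For the paraboloid in three dimensions, over prime fields in which $-1$ is not a square, Lewko (\cite{Le26}) and Miao and Xie (\cite{MX26}) have reached $r>10/3$. For large $d$ the exponents in these papers are $2+\frac{4+o(1)}{d}$, while the threshold is $2+\frac2{d-1}$.

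Less is known in higher codimension. With square root cancellation, the Tomas-Stein argument gives $r\ge\frac{4d}{n}-2$. Counting solutions of equations can give the threshold when $2d/n$ is an even integer, as it does for the moment curve in \cite{MT04}. Our aim is to reach $2d/n$ for all $n$ and $d$ under a single curvature hypothesis.

We first fix notation. Let $\chi$ be a nontrivial additive character of $\F_q$, and let $1\le n<d$. Let $S\subset\A^d$ be a smooth, geometrically irreducible, locally closed variety of dimension $n$ over $\F_q$, whose closure has degree at most $\delta$. The measure $d\sigma$ gives mass $q^{-n}$ to each rational point, so that
$$(fd\sigma)^\vee(x)=q^{-n}\sum_{\xi\in S(\F_q)}f(\xi)\chi(x\cdot\xi).$$
Norms in $x\in\F_q^d$ are taken with counting measure. We write $X\lesssim Y$ if $X\le CY$, and $X\lessapprox Y$ if $X\le C_\varepsilon q^\varepsilon Y$ for every $\varepsilon>0$. The constants may depend on $d$, $\delta$ and the Lebesgue exponents. Geometric notions refer to the algebraic closure $\overline\F_q$.

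\section{The extension problem and statement of results}
Let $R^*(p\to r)$ be the least constant in the inequality
$$\|(fd\sigma)^\vee\|_{L^r(\F_q^d)}\le R^*(p\to r)\|f\|_{L^p(S,d\sigma)}.$$
For $\xi\in S$ put $N_\xi=\{v: v\cdot T_\xi S=0\}$. We call $S$ \emph{curved} if every nonzero $v\in\overline\F_q^{\,d}$ lies in $N_\xi$ for only finitely many $\xi\in S$. Equivalently, $\xi\mapsto v\cdot\xi$ has finitely many critical points.

\subsection{$L^\infty-L^r$ estimate}
\begin{theorem}\label{main}
If $S$ is curved, then
$$R^*(\infty\to 2d/n)\lessapprox1.$$
If in addition the characteristic exceeds $\delta$, then $R^*(\infty\to r)\lesssim1$ for all $r>2d/n$.
\end{theorem}

The exponent is sharp whenever $|S(\F_q)|\sim q^n$. Indeed, for $r\ge2$, Plancherel's theorem and H\"older's inequality give
$$q^{(d-n)/2}\sim\|(d\sigma)^\vee\|_2\le q^{d/2-d/r}\|(d\sigma)^\vee\|_r.$$
Some curvature hypothesis is needed, since the cone in $\F_q^3$ requires $r\ge4$ (\cite{MT04}). We do not remove $q^\varepsilon$ at the endpoint, and we do not determine the least admissible $p$.

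\begin{remark}
For odd $q$, paraboloids and spheres of nonzero radius are curved. So is the affine part of any smooth complete intersection $\{F_1=\dots=F_{d-n}=0\}\subset\PP^d$ with degrees $e_i\ge2$ which is transverse to the hyperplane at infinity. To see this, note that the gradients of the $F_i$ in the affine variables embed $\bigoplus\cO(1-e_i)$ as a subbundle of $\cO^d$, with fibre $N_\xi$ at $\xi\in S$. This bundle has no nonzero section on a complete curve. Thus, for instance, such an intersection of two quadrics satisfies $R^*(\infty\to\frac{2d}{d-2})\lessapprox1$.
\end{remark}

\subsection{$L^2$ estimate on subvarieties}
Theorem \ref{main} rests on the next inequality. The variety $Z$ may be singular and of any degree, and it need not be transverse to the spaces $N_\xi$.

\begin{theorem}\label{variety}
Let $S$ be curved, and let $Z\subset\A^d$ be an irreducible closed variety of dimension $n$ over $\overline\F_q$. Then
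$$\sum_{x\in Z\cap\F_q^d}\mult_x(Z)\,|(fd\sigma)^\vee(x)|^2\lessapprox\deg Z\,\|f\|_\infty^2,$$
with constants independent of $Z$.
\end{theorem}

\subsection{Mean values of Dirichlet polynomials}
Montgomery's mean value conjecture (\cite[Chapter 7]{Mo94}) predicts that, for $|a_k|\le1$ and $2\le r\le4$,
$$\int_0^T\Big|\sum_{k\le N}a_kk^{-it}\Big|^rdt\le C_\varepsilon N^{r/2+\varepsilon}(T+N^{r/2}).$$
In $\F_q[t]$, the functions $k^{it}$ correspond to the characters $\omega$ of the group
$$(1+t^{-1}\F_q[[t^{-1}]])/(1+t^{-d-1}\F_q[[t^{-1}]]),$$
evaluated on a monic polynomial $F$ through $F/t^{\deg F}$. There are $q^d$ of them.

\begin{theorem}\label{dirichlet}
Let $1\le n<d<\operatorname{char}\F_q$, and put $N=q^n$, $T=q^d$. If $|a_F|\le1$, then for every real $r\ge2$,
$$\sum_\omega\Big|\sum_{\substack{F\ \mathrm{monic}\\ \deg F=n}}a_F\,\omega(F)\Big|^r\lessapprox N^{r/2}(T+N^{r/2}).$$
\end{theorem}

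The constants depend on $d$, so this is a statement about large $q$.

\subsection{Outline of this paper}
Our model is Weil's estimate for curves, which comes from the Hodge index theorem on a product of two curves. We work on a cover of $Z\times S$, of dimension $2n$, and Section 3 supplies a substitute for the index theorem there. In Section 4 we deduce Theorem \ref{main} from Theorem \ref{variety}. Theorems \ref{variety} and \ref{dirichlet} are proved in Sections 5 and 6.

\section{Inequalities for intersection numbers}
In this section varieties are over $\overline\F_q$, and divisors and cycles have rational coefficients. Cohomology has coefficients in $\Lambda=\overline\Q_\ell$, with Tate twists omitted. Implied constants depend only on dimensions. We write $D\prec tL$ if both $tL+D$ and $tL-D$ are nef. Only the following proposition is used later.

\begin{proposition}\label{norm}
Let $X$ be smooth and projective of pure dimension $2n$, and let $L$ be a nef divisor which is big on each component. On the $\Q$-subalgebra of $H^*(X)$ generated by the divisors $D$ with $D\prec tL$ for some $t$, there is a seminorm with the following properties for homogeneous $\alpha,\beta$.
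\begin{enumerate}
\item[(a)] $|\int\alpha\beta|\le\|\alpha\|\|\beta\|$.
\item[(b)] $\|D\alpha\|\lesssim t\|\alpha\|$ if $D\prec tL$.
\item[(c)] $\|\alpha\|^2\lesssim|\int\alpha^2|+\|L\alpha\|^2$ if $\alpha\in H^{2n}(X)$.
\item[(d)] If the $D_i$ are effective with disjoint supports and $\sum D_i\prec tL$, then $D_i\prec tL$ and $\|\sum c_iD_i\|^2\lesssim t\sum c_i^2\int D_iL^{2n-1}$.
\end{enumerate}
\end{proposition}

Over $\mathbb C$ one would use the Hodge norm. Here we need a semidefinite form of the positivity in Grothendieck's Hodge standard conjecture. Knowing no reference for it, we prove it below.

A \emph{pure sheaf} will mean a perverse sheaf which comes from a pure one over a finite field. From \cite[\S\S4.1, 5.3, 5.4]{BBD} we use that pure sheaves are semisimple, that they satisfy the decomposition theorem, and the following two facts for a pure sheaf $\cF$ on a projective variety $B$.

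\emph{Hard Lefschetz.} For ample $A$, the map $A^i:H^{-i}(B,\cF)\to H^i(B,\cF)$ is bijective.

\emph{Weak Lefschetz.} For a general hyperplane section $Y$, the sheaf $\cF_Y=\cF|_Y[-1]$ is pure. Restriction $H^{i-1}(B,\cF)\to H^i(Y,\cF_Y)$ is bijective for $i\le-1$, and the Gysin map $H^i(Y,\cF_Y)\to H^{i+1}(B,\cF)$ is bijective for $i\ge1$. The last assertion holds for every $\cF\in{}^pD^{\le0}$.

\subsection{Positive elements of $\Lambda$}
A \emph{system} consists of a pure sheaf $\cF$ on a projective variety $B$, a nonzero $v\in H^{-1}(B,\cF)$, a subspace $W\subset\operatorname{Pic}(B)_\Q$, an ample $A\in W$ and a linear map $\theta:W\to\Lambda$ such that
$$Dv=\theta(D)Av,\qquad DD'v=0\qquad(D,D'\in W).$$
Let $\cP$ be the set of values $\theta(D)$, over all systems and all ample $D\in W$. By hard Lefschetz, $0\notin\cP$. Any ample class in $W$ can serve as $A$, so ratios of values of one system at ample classes lie in $\cP$. Put
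$$\overline\cP=\{y\in\Lambda: y+\varepsilon\in\cP\text{ for all rational }\varepsilon>0\}.$$

\begin{lemma}\label{semifield}
The set $\cP$ contains $\Q_{>0}$ and is closed under sums, products and quotients. If $\mu\in\cP$, then $\mu\overline\cP\subset\overline\cP$ and $(\mu-1)^2\in\overline\cP$. There is a $\Q$-linear map $\varphi:\Lambda\to\mathbb R$ with $\varphi(1)=1$ which is nonnegative on $\overline\cP$.
\end{lemma}

\begin{proof}
The constant sheaf on $\PP^1$ gives $\Q_{>0}$. Given two systems, restrict $\cF\boxtimes\cF'$ and $v\otimes v'$ to a general $Y\in|m(A+A')|$ in $B\times B'$, with $m$ large. We obtain a nonzero class $u\in H^{-1}$. The Gysin image of $(D+D')u$ is
$$m(A+A')(D+D')(v\otimes v')=m(\theta(D)+\theta'(D'))\,Av\otimes A'v'.$$
Any product of three classes in $W\oplus W'$ kills $v\otimes v'$. By weak Lefschetz, $u$ therefore defines a system whose linear map is proportional to $\theta+\theta'$.

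Let $\mu=\theta(D)$ and $\mu'=\theta'(D')$ with $D,D'$ ample. For small $\varepsilon>0$, the classes
$$D+D',\qquad\tfrac12(A+A'),\qquad(D-\varepsilon A)+\varepsilon A',\qquad\varepsilon A+(D'-\varepsilon A')$$
are ample, and $\theta+\theta'$ takes the values $\mu+\mu',1,\mu,\mu'$ on them. Hence $\mu+\mu'$ and $\mu/\mu'$ lie in $\cP$, and closure under products follows.

For small rational $c>0$ the class $A-cD$ is ample, so $c^{-1}-\mu\in\cP$. For $y\in\overline\cP$ we get $y\mu+\varepsilon/c=(y+\varepsilon)\mu+\varepsilon(c^{-1}-\mu)\in\cP$. Also $\lambda=c(\mu-1)$ has $1\pm\lambda\in\cP$, and Bernstein's identity
$$\lambda^2+\frac1{k-1}=\sum_{j=0}^k\frac{(k-2j)^2}{k(k-1)}\binom kj\Big(\frac{1+\lambda}2\Big)^j\Big(\frac{1-\lambda}2\Big)^{k-j}$$
shows that $\lambda^2\in\overline\cP$.

Finally, $y\mapsto\inf\{c\in\Q:c-y\in\cP\}$ is finite and sublinear on $\cP-\cP$, and is the identity on $\Q$, because $0\notin\cP$. The Hahn-Banach theorem gives a $\Q$-linear $\varphi$ below it. Extend $\varphi$ linearly to $\Lambda$.
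\end{proof}

\subsection{Primitive classes}
Let $X$ be smooth, projective and connected, of dimension $2n\ge2$, with $L$ ample. Let $V$ be the kernel of $L$ on $H^{2n}(X)$, with the nondegenerate form $Q(v,v')=(-1)^n\int vv'$. Detecting a primitive class on a singular hypersurface through a cycle, as we do next, is an idea of Thomas (\cite{Th05}). Its formulation by perverse sheaves is in \cite{BFNP}.

\begin{lemma}\label{rankone}
Let $a_+,a_-\in V$ be orthogonal projections of algebraic classes, and put $Q_s(v,v)=Q(v,v)-\sum_\pm s_\pm Q(v,a_\pm)^2$. For all sufficiently small positive rationals $s_\pm,t_\pm$, the form $Q_s$ is nondegenerate and the eigenvalues of $Q_s^{-1}Q_t$ lie in $\cP$.
\end{lemma}

\begin{proof}
\emph{Step 1.} After rescaling, we may suppose that $a_\pm$ is the projection of a smooth connected subvariety $C_\pm$. We recall Kleiman's argument (\cite{Kl69}). Given an algebraic class $\alpha\in H^{2n}$, there is a vector bundle of rank $k\ge n$ whose Chern character is a nonzero multiple of $\alpha$ plus a polynomial in $L$. Twist it by a high power of $L$. Its class $c_n$ is a nonzero multiple of $\alpha$ modulo $\Q L^n$. For general sections $u_0,\dots,u_{k-n}$, the zero scheme of $\sum\lambda_ju_j$ in $X\times\PP^{k-n}$ is smooth of dimension $n$. It is connected by the Lefschetz theorem for ample bundles. It embeds in $X$, since the rank of $(u_j)$ drops by two only in codimension $2n+2$. Its image has class $c_n$.

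\emph{Step 2.} Take $m$ large, and let $\pi:\mathcal X\to\Pi=|mL|\cong\PP^e$ be the universal hypersurface. Let $h$ be the hyperplane class of $\Pi$. By the relative weak Lefschetz theorem and duality, the $i$th perverse cohomology sheaf of $R\pi_*\Lambda[2n-1+e]$ is constant for $i\ne0$. Its fibre is $H^{2n-1+i}(X)$ for $i<0$ and $H^{2n+1+i}(X)$ for $i>0$. Let $\cF$ be the one with $i=0$. It is pure and self-dual.

A class $v\in V$ vanishes on the smooth fibres of $\pi$, so it has no component with $i>0$. It therefore defines a class in $H^{1-e}(\Pi,\cF)$, again written $v$, and $(h^{e-1}v,v')=\int_Xvv'$. In particular $V\to H^{1-e}(\Pi,\cF)$ is injective. It is bijective by a dimension count. Indeed, $\mathcal X$ is a projective bundle over $X$, so $H^{2n}(\mathcal X)\cong\bigoplus_{j\le n}H^{2j}(X)$, while the constant summands contribute $H^{2n+2}(X)\oplus\bigoplus_{j<n}H^{2j}(X)$.

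\emph{Step 3.} Let $C$ be one of $C_\pm$, and let $X_b$, $b\in\Pi$, be a general hypersurface containing it. It is smooth off $C$. On $C$ it is singular at the finitely many zeros of a general section of the rank $n$ bundle $N^*_{C/X}(mL)$. Weak Lefschetz, applied to the extension by zero of $\Lambda[2n]$ from $X\setminus C$ embedded by the hypersurfaces through $C$, gives
$$H_c^{2n}(X_b\setminus C)\cong H_c^{2n+2}(X\setminus C)=H^{2n+2}(X).$$
Hence $\dim H^{2n}(X_b)\le1+\dim H^{2n+2}(X)$, and the stalk $H^{1-e}(\cF_b)$ has dimension at most one.

Let $l$ be a general line through $b$. Then $\mathcal X_l=\pi^{-1}(l)$ is smooth, and the description in Step 2 holds over $l$ with the same constant sheaves. So $\cF|_l[1-e]$ is pure. It splits orthogonally as $\mathcal G\oplus\mathcal G_b$, where $\mathcal G_b$ is supported at $b$, with rank at most one, and $\mathcal G$ has no summand supported at $b$. The cycle $C\times\{b\}$ gives a class in $\mathcal G_b$. By the normal bundle sequence its self-intersection in $\mathcal X_l$ is $(-1)^n\gamma$, where
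$$\gamma=\int_Cc_n(N^*_{C/X}(mL))$$
is a positive integer for large $m$. Thus this class spans $\mathcal G_b$, and the component $v_{\mathcal G}$ of $v\in V$ satisfies
\begin{equation}\label{line}
(-1)^n(v_{\mathcal G},v_{\mathcal G})=Q(v,v)-\gamma^{-1}\Big(\int_Cv\Big)^2.
\end{equation}

\emph{Step 4.} Blow up the two points $b_\pm$ to obtain $\widetilde\Pi$, with exceptional divisors $E_\pm$. Let $\widetilde\cF$ be the intermediate extension of $\cF$ from $\Pi\setminus\{b_\pm\}$. Since $\widetilde\cF|_{E_\pm}\in{}^pD^{\le-1}$, the summands of its direct image supported at $b_\pm$ lie in degrees at most $e-2$. By duality they lie in degrees at least $2-e$. Hence $H^{1-e}(\widetilde\Pi,\widetilde\cF)=V$.

The restriction of $\widetilde\cF[1-e]$ to the strict transform of a general $l$ is pure, and has no summand supported on $E_\pm$. So it is $\mathcal G$. The class $v$ restricts to $v_{\mathcal G}$, because $H^0(l,\mathcal G)\to H^0(l\setminus b,\mathcal G)$ is injective. Thus \eqref{line} is the form on $V$ given by $(-1)^n(h-E_\pm)^{e-1}$. Since $hE_\pm=E_+E_-=0$, a product of $e-1$ classes $h-\sum_\pm\tau_{j,\pm}E_\pm$ gives the form $(-1)^nQ_s$ with $s_\pm=\gamma_\pm^{-1}\prod_j\tau_{j,\pm}$.

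These classes are ample for small positive $\tau_{j,\pm}$. Cut $\widetilde\Pi$ by general members of multiples of $e-2$ of them. We obtain a pure sheaf on a surface with $H^{-1}=V$, $H^1=V^*$ and $H^3=0$, on which two ample classes induce $(-1)^nQ_s$ and $(-1)^nQ_t$. Hard Lefschetz gives nondegeneracy, and each eigenvector defines a system.
\end{proof}

\begin{lemma}\label{positive}
If $a\in V$ is the projection of an algebraic class, then $Q(a,a)\in\overline\cP$.
\end{lemma}

\begin{proof}
We may suppose that there is an algebraic $b\in V$, orthogonal to $a$, with $\kappa=Q(b,b)\in\Q_{>0}$. To arrange this, multiply $X$ by a smooth quadric of dimension $2n$. Let $h$ be its hyperplane class and $\tau$ the difference of its rulings. Replace $a$ by $a\otimes\tau$, which doubles $Q(a,a)$, and take $b=\sum_{i=0}^{2n}(-L)^ih^{2n-i}$.

Put $y=Q(a,a)$ and suppose $y\ne0$. Apply Lemma \ref{rankone} with $a_\pm=b\pm a$, $s_\pm=s$ and $t_\pm=s\mp t$, where $0<t<s$ are small. The operator $Q_s^{-1}Q_t-1$ sends $b$ to $\frac{2t\kappa}{1-2sy}a$ and $a$ to $\frac{2ty}{1-2s\kappa}b$. So some $\mu\in\cP$ satisfies
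$$(\mu-1)^2=\frac{4t^2\kappa}{1-2s\kappa}\,u,\qquad u=\frac y{1-2sy}.$$
By Lemma \ref{semifield}, $u\in\overline\cP$. Hence $1-2sy=(1+2su)^{-1}\in\cP$, and
$$(1-2s\varepsilon)y+\varepsilon=(u+\varepsilon)(1-2sy)\in\cP$$
for all small rational $\varepsilon>0$.
\end{proof}

\subsection{Motivated classes}
Now let $X$ be smooth and projective of pure dimension $m$, with $L$ ample. Let $*$ be the Weyl element of the Lefschetz $\mathfrak{sl}_2$-action. For primitive $a\in H^{m-r}$ it is given by $*(L^ia/i!)=(-1)^iL^{r-i}a/(r-i)!$. On $H^{2j}$ put
$$\langle a,b\rangle=(-1)^j\int a\cdot{*b}.$$
This form is symmetric and multiplicative on products of varieties. The Lefschetz decomposition is orthogonal for it.

We have $\langle\alpha,\alpha\rangle\in\overline\cP$ for every algebraic $\alpha$. Indeed, let $L^ia$ be a Lefschetz component of $\alpha$, with $a\in H^{2j}$ primitive and $r=m-2j$. On $X\times\PP^r$, the primitive projection of $\alpha h^{r-i}$ is $\pm\frac1{r+1}\sum_k(-L)^kh^{r-k}a$. Lemma \ref{positive} then gives $(-1)^j\int a^2L^r\in\overline\cP$. This number is a positive rational multiple of $\langle L^ia,L^ia\rangle$.

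A class on $X$ is \emph{motivated} if it has the form $c=\operatorname{pr}_{X*}(u\cdot{*b})$. Here $Y$ is a polarized smooth projective variety, possibly disconnected, and $u,b$ are algebraic classes on $X\times Y$ and $Y$. By Andr\'e (\cite[\S2]{An96}), motivated classes form $\Q$-algebras which contain the algebraic classes. They are stable under pullback, pushforward, $*$ and the Lefschetz projections.

\begin{lemma}\label{motivated}
If $c$ is a homogeneous motivated class, then $\varphi\langle c,c\rangle\ge0$.
\end{lemma}

\begin{proof}
We imitate the proof that an infinite exchangeable sequence has nonnegative correlations. Add to $Y$ a projective space on which $u=0$ and $b$ is a linear subspace. Then $\langle b,b\rangle\in\cP$. On $X\times Y^k$, let $u_i$ be the product of $u$, placed on $X$ and the $i$th copy of $Y$, with $b$ on each other copy. Since $\sum u_i$ is algebraic,
$$k\langle u,u\rangle\langle b,b\rangle^{k-1}+k(k-1)\langle c,c\rangle\langle b,b\rangle^{k-2}\in\overline\cP.$$
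Divide by $k(k-1)\langle b,b\rangle^{k-2}$, apply $\varphi$, and let $k\to\infty$.
\end{proof}

Thus $\|a\|^2=\varphi\langle a,a\rangle$ defines a seminorm on motivated classes, with different degrees orthogonal. The operator $*$ is an isometry. Hence $|\varphi\int ab|\le\|a\|\|b\|$, with equality for homogeneous $a$ and $b=*a$. From the Lefschetz decomposition we get $\|La\|\lesssim\|a\|$. For $a\in H^{2j}$ and $r=m-2j\ge0$, we also get $\|L^ra\|\sim\|a\|$ and
\begin{equation}\label{almost}
\|a\|^2\lesssim\Big|\varphi\int a^2L^r\Big|+\|L^{r+1}a\|^2,
\end{equation}
since $\|L^{r+1}a\|$ controls the nonprimitive part of $a$.

\begin{lemma}\label{bounded}
If $L=L_1+L_2$ with $L_1,L_2$ ample, then $\|L_1a\|\lesssim\|a\|$ for all motivated $a$.
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Choose smooth $Y_\nu\in|kL_\nu|$, and let $i:Y=Y_1\sqcup Y_2\to X$. Polarize $Y$ by $L$, and divide both $\int_Y$ and $i_*$ by $k$. Then $i_*i^*=L$. It suffices to bound $i^*$, for then its adjoint $i_*$ is bounded too.

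We bound $i^*$ on $H^{2j}$ and $H^{2m-2j}$ by induction on $j\le m/2$. Put $r=m-2j$. For motivated $c\in H^{2j-2}(Y_\nu)$, inequality \eqref{almost} gives
$$\|i_*c\|^2\lesssim\Big|\varphi\int_{Y_\nu}c^2L_\nu L^r\Big|+\|i_*(L^{r+1}c)\|^2\lesssim\|c\|^2.$$
The first term is controlled by the induction on $m$. In the second, $i_*$ is adjoint to $i^*$ on $H^{2j-2}(X)$, which is already bounded. By duality, $i^*$ is bounded on $H^{2m-2j}(X)$. If $r=0$ we are done. Otherwise, for $a\in H^{2j}(X)$, inequality \eqref{almost} on $Y$ gives
$$\|i^*a\|^2\lesssim\Big|\varphi\int_Xa^2L^r\Big|+\|i^*(L^ra)\|^2\lesssim\|a\|^2.\qedhere$$
\end{proof}

\subsection{Proof of Proposition \ref{norm}}
Fix an ample $A$. Define $\|\alpha\|$ as the upper limit, as $\varepsilon\to0^+$, of the seminorms for $L'=L+\varepsilon A$. If $D\prec tL$, apply Lemma \ref{bounded} to the classes $\frac12L'\pm\frac1{2t}D$. This gives (b), uniformly in $\varepsilon$ and for all motivated classes. It also shows that the upper limit is finite. Property (a) holds because $\int\alpha\beta$ is rational.

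For any divisor $D$, inequality \eqref{almost} reads
\begin{equation}\label{divisor}
\|D\|_{L'}^2\lesssim\Big|\int D^2L'^{2n-2}\Big|+\sum_{X'}\frac{(\int_{X'}DL'^{2n-1})^2}{\int_{X'}L'^{2n}},
\end{equation}
where $X'$ runs over the components of $X$. So $\|A\|_{L'}$ stays bounded, and $\|\varepsilon A\alpha\|_{L'}\to0$ by (b). Now (c) follows from \eqref{almost}.

For (d), put $E=\sum D_i$. On a curve inside $\supp E$, the degree of $D_i$ is zero or equals that of $E$. On any other curve it lies between these two values. Hence $D_i\prec tL$. Take $D=\sum c_iD_i$ in \eqref{divisor}. For the first term use $D^2=\sum c_i^2D_iE$ and $|\int D_iEL^{2n-2}|\le t\int D_iL^{2n-1}$. For the second use Cauchy-Schwarz and $\int_{X'}EL^{2n-1}\le t\int_{X'}L^{2n}$. \qed

\section{Proof of the $L^\infty-L^r$ estimate (Theorem \ref{main})}
We assume Theorem \ref{variety}, together with the following lemma, which is proved at the end of this section.

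\begin{lemma}\label{cover}
For every finite nonempty $G\subset\A^d$ there is an effective $n$-cycle $Z$ with rational coefficients such that $\mult_xZ\ge1$ for all $x\in G$ and $\deg Z\lesssim|G|^{1-n/d}$.
\end{lemma}

Let $|f|\le1$, and put $G=\{x:|(fd\sigma)^\vee(x)|>\lambda\}$. Applying Theorem \ref{variety} to each component of $Z$, we get $\lambda^2|G|\lessapprox|G|^{1-n/d}$, that is,
$$|G|\lessapprox\lambda^{-2d/n}.$$
Values below $q^{-d}$ are negligible. Summing over the remaining $O(\log q)$ dyadic values of $\lambda$ proves the first assertion.

The second follows by the usual $\varepsilon$-removal argument (compare \cite{Le19}). Extend $f$ by zero and $d\sigma$ by the same formula to the affine closure of $S$. For $x\ne0$ the function $x\cdot\xi$ is nonconstant on $S$, and its poles have order at most $\delta<\operatorname{char}\F_q$. Its Artin-Schreier sheaf is therefore geometrically nontrivial. Deligne's theorem (\cite{De80}) and the Betti number bounds of \cite{Ka01} give $|(d\sigma)^\vee(x)|\lesssim q^{-1/2}$.

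Pair $(fd\sigma)^\vee$ with its sign on $G$ and apply Cauchy-Schwarz in $\xi$. This yields
$$\lambda^2|G|^2\lesssim|G|+q^{-1/2}|G|^2.$$
So $|G|\lesssim\lambda^{-2}$ for $\lambda\ge Cq^{-1/4}$, and these values contribute $O(1)$ to $\|(fd\sigma)^\vee\|_r^r$. The smaller values contribute $\lessapprox q^{-(r-2d/n)/4}$. This completes the proof.

\subsection{Proof of Lemma \ref{cover}}
We use the polynomial method with multiplicities (see \cite{DKSS}), descending from $\A^d$ one dimension at a time. Suppose that $Z=\sum a_VV$ has dimension $j>n$, with $\mult_xZ\ge1$ on $G$ and $\deg Z\lesssim|G|^{1-j/d}$. Discard the components which miss $G$. Put
$$m_x=1/\mult_xZ,\qquad\mu_V=\sum_{x\in G}m_x^j\mult_xV.$$
Then $\sum a_V\mu_V\le|G|$.

Let $t$ be large and divisible. Vanishing to order $tm_x$ on $V$ at every $x\in G\cap V$ imposes $(\mu_V+o(1))t^j/j!$ conditions. By the Hilbert polynomial of $V$, they can be met by a polynomial $P_V$ which is nonzero on $V$ and has degree at most $2t(\mu_V/\deg V)^{1/j}$. Its divisor on $V$ has multiplicity at least $tm_x\mult_xV$ at $x$ (\cite[Corollary 12.4]{Fu98}). Thus $Z'=t^{-1}\sum a_V\operatorname{div}_V(P_V)$ has multiplicity at least one on $G$. By H\"older's inequality,
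$$\deg Z'\le2(\deg Z)^{1-1/j}|G|^{1/j}\lesssim|G|^{1-(j-1)/d}.\qed$$

\section{Proof of the $L^2$ estimate on subvarieties (Theorem \ref{variety})}
Let $C(Z)\subset\A^d$ be the cone over the points of $Z$ at infinity. It has dimension $n$. Write $v^q=(v_1^q,\dots,v_d^q)$.

\begin{lemma}\label{key}
Let $Z$ be irreducible of dimension $n$. In place of assuming that $S$ is curved, suppose that
\begin{equation}\label{hyp}
\dim\{(v,\xi)\in C(Z)\times S: v^q\in N_\xi\}\le n.
\end{equation}
Then for $|f|\le1$,
$$\sum_{x\in Z\cap\F_q^d}\mult_x(Z)\,|(fd\sigma)^\vee(x)|^2\lesssim q^3\deg Z.$$
\end{lemma}

Assume the lemma for now. A curved $S$ satisfies \eqref{hyp} for every $Z$. The pair $(S^k,Z^k)$ satisfies it as well, since $C(Z^k)\subset C(Z)^k$. Degrees and multiplicities multiply in products. Apply the lemma to $f^{\otimes k}$ and take $k$th roots. We obtain the bound $C_kq^{3/k}\deg Z$, which is Theorem \ref{variety}.

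The rest of this section proves Lemma \ref{key}. We shall represent the exponential sum as $\int\alpha\beta$, where $\alpha$ and $\beta$ are primitive up to errors supported at infinity. Hypothesis \eqref{hyp} makes the error for $\beta$ small.

\subsection{A projective model}
Consider the \'etale cover of $Z\times S$, of degree $q$, given by
$$U=\{(x,\xi,z): z^q-z=x^q\cdot(\xi^q-\xi)\}.$$
On $U$, the function $w=x\cdot\xi-z$ satisfies
\begin{equation}\label{w}
w^q-w=(x^q-x)\cdot\xi.
\end{equation}
Let $\overline U$ be the closure of $U$ in $\PP^d\times\PP^d\times\PP^{d+1}$ under the map $(x;\xi;(\xi,z))$. By \cite{dJ96} there is an alteration $X\to\overline U$, with $X$ smooth and projective, on which the finitely many ideals below become invertible. Repeating components, we may assume that it has the same degree over each component of $\overline U$. We divide integrals and squared seminorms on $X$ by this degree.

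We use the following effective divisors on $X$.
\begin{itemize}
\item $H,K,K'$ are the pullbacks of the three hyperplanes at infinity, and $s=qH$.
\item $A=\sum A_x$ is cut out by the points $x\in Z\cap\F_q^d$ of the first factor.
\item $F_\xi$ is cut out by the point $\xi\in S(\F_q)$ of the second factor.
\item $B=\sum B_{\xi,b}$ is cut out by the points $(\xi,b)\in S(\F_q)\times\F_q$ of the third factor.
\item $\Theta$ is defined as follows. Choose polynomials $P_i$ of degree at most $\delta$ which generate the ideal of $S$ at each point of $S$ (cones over general projections will do). Regard $1$ and the maximal minors of the matrices $(x^q,\nabla P_{i_1},\dots,\nabla P_{i_{d-n}})$ as sections of $\cO(s+d\delta K)$. Then $\Theta$ is their base divisor.
\end{itemize}
Let $X^\circ\subset X$ be the open set where $\xi\in S$. There $\Theta$ is locally the base divisor of the sections $1$ and $x^q\cdot\tau$ of $\cO(s)$, where $\tau$ runs over vector fields on $S$. So $\Theta\le s$ on $X^\circ$. By \eqref{hyp},
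\begin{equation}\label{small}
\text{the image of $\Theta\cap X^\circ$ in $\overline U$ has dimension at most $n$,}
\end{equation}
since we lose one dimension by projectivizing $v$ and gain at most one from $z$. The equation of $U$ gives $K'\le H+K$. Equation \eqref{w} gives $K'=K$ off $H$.

Write $\min(D,E)$ for the divisor of the ideal $\cO(-D)+\cO(-E)$. Removing it from $D$ and $E$ leaves divisors with disjoint supports. For $j=1,2$ put
$$A_j=\min(A,jK),\qquad A^*=A-A_1,\qquad A'=A_2-A_1,$$
$$B_j=\min(B,j\Theta),\qquad B^*=B-B_1,\qquad B'=B_2-B_1.$$
Then $0\le A'\le A^*$, and $A^*-A'$ is disjoint from $A_1-A'$. The same holds for $B$. A subscript $x$ or $(\xi,b)$ denotes the part of a divisor over that point.

Near $\supp A^*$ we have $K=A_1$, so the right side of \eqref{w} is regular there and vanishes on $A^*$. Hence $w$ takes values in $\F_q$ on $\supp A^*$. According to the value $a$ of $w$, we get decompositions with disjoint supports
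$$A^*=\sum A^*_{x,a},\qquad A'=\sum A'_{x,a}.$$

The ideal sheaf of any subset of $\F_q^k\subset\PP^k$ is generated by forms of degree at most $kq$. Thus we can fix $M=C(s+K+K')$, with $C\lesssim1$, so that the divisors
$$M-A,\quad M-A_j,\quad M-2\Theta,\quad qM-B,\quad qM-B_j$$
are base point free, and so are $M-A_x$ and $M-(A_j)_x$. Define
$$L=5M-A_1-A_2-\frac{B_1+B_2}q,\qquad L_\varepsilon=L+\varepsilon\Big(2M-A-\frac Bq\Big).$$
Both are nef, and big on every component. We have
\begin{equation}\label{dominate}
s,K,K',A_1,A'\prec O(1)L,\qquad B_1,B'\prec O(q)L,\qquad A^*,B^*,B\prec O(q/\varepsilon)L_\varepsilon.
\end{equation}

\subsection{Two volume estimates}
An intersection number of nef divisors does not decrease when one factor is replaced by a nef divisor exceeding it by an effective divisor. In particular,
\begin{equation}\label{volume}
\int M^{2n}\lesssim\int(s+K)^{2n}\lesssim q^{n+1}\deg Z.
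\end{equation}
We claim that
\begin{equation}\label{volumes}
\int(A_1+A_2)_xL^{2n-1}\lesssim q\mult_xZ,\qquad\int(B_1+B_2)L^{2n-1}\lesssim q^3\deg Z.
\end{equation}
Note that $A_1+A_2$ and $B_1+B_2$ are disjoint, since the first misses $H$ and the second lies in $H$. Put $M_0=5M$.

For the first estimate, let $\Delta=(A_1+A_2)_x\le2A_x$. Then
$$\int\Delta L^{2n-1}\le\int\big(M_0^{2n}-(M_0-\Delta)^{2n}\big)\le\int\big(M_0^{2n}-(M_0-2A_x)^{2n}\big).$$
We have $A_xM=2CA_xK$. The number $\int A_x^iK^{2n-i}$ vanishes unless $i=n$, when it is $\pm q\mult_x(Z)\deg S$. This proves the first estimate.

For the second, put $\Delta=(B_1+B_2)/q$. The divisors $M_1=M_0-\Delta$ and $J=M_0-\Theta$ are nef. Define
$$e_j=\int J^j(M_0^{2n-j}-M_1^{2n-j})=\sum_{i=0}^{k}\int\Delta J^jM_0^iM_1^{k-i},\qquad k=2n-j-1.$$
Let $\Theta^\circ$ be the part of $\Theta$ formed by the components meeting $X^\circ$. Since $\supp\Delta\subset X^\circ$, we have $\Delta\le3\Theta^\circ/q$ and $\Theta^\circ\Delta=\Theta\Delta$. If $j\le n-2$, then $k>n$, so $\int\Theta^\circ J^jM_0^k=0$ by \eqref{small}. Consequently, for $0\le i\le k$,
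\begin{align*}
\int\Theta^\circ J^jM_0^iM_1^{k-i}
&=-\int\Theta^\circ J^jM_0^i(M_0^{k-i}-M_1^{k-i})\\
&=\sum_{l=i}^{k-1}\int(J-M_0)J^j\Delta M_0^lM_1^{k-1-l}\le e_{j+1}.
\end{align*}
Thus $e_j\lesssim e_{j+1}/q$ for $j\le n-2$. Also $e_{n-1}\le\int M_0^{2n}$, so \eqref{volume} gives $e_0\lesssim q^2\deg Z$. Since $\int\Delta L^{2n-1}\le e_0$, the claim follows.

\subsection{The cohomology classes}
We use the following observation twice. Let $D^*,D',D_1$ be divisors with $\supp D'\subset\supp D^*$ and $(D^*-D')(D_1-D')=0$. Let $\Phi(y)$ be a form of degree $n$ in $y,D_1,s$ such that $\Phi(D^*)$ restricts to zero on $\supp D^*$. The class $\gamma=\Phi(D^*)-\Phi(0)$ is a multiple of $D^*$. Therefore
\begin{equation}\label{rules}
\begin{gathered}
D^*\gamma=-D^*\Phi(0),\qquad D'\gamma=-D'\Phi(0),\qquad\gamma^2=-\gamma\Phi(0),\\
(D_1-D')\gamma=(D_1-D')(\Phi(D')-\Phi(0)).
\end{gathered}
\end{equation}
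In particular, $D'\gamma$ and $D_1\gamma$ are products of $D'$ with forms of degree $n$ in $D',D_1,s$.

First take $(D^*,D',D_1)=(A^*_{x,a},A'_{x,a},A_1)$ and $\Phi(y)=(y+A_1)^n$. Near $\supp D^*$ we have $\Phi(D^*)=A_x^n$. This vanishes on $\supp A_x$, because the exceptional divisor of the blow-up of $Z$ at $x$ has dimension $n-1$. Call the resulting class $\alpha_{x,a}$.

Next take $(D^*,D',D_1)=(B^*_{\xi,b},B'_{\xi,b},B_1)$ and
$$\Phi(y)=\sum_{i=0}^n(y+B_1)^i(s-B_1)^{n-i}.$$
To check the vanishing condition, denote the point by $(\xi_0,b)$. Choose local parameters $u_1,\dots,u_n$ of $S$ at $\xi_0$, and put $u_0=z-b$. Locally $\xi^q-\xi=\sum u_i\tau_i$, where the vectors $\tau_i(\xi_0)$ form a basis of $T_{\xi_0}S$. The equation of $U$ becomes
$$\sum_{i=0}^nu_i\rho_i=0,\qquad\rho_0=1-u_0^{q-1},\quad\rho_i=x^q\cdot\tau_i.$$
Regard the $\rho_i$ as sections of $\cO(s)$. The $u_i$ generate $\cO(-B)$, and together with the $\rho_i$ they generate $\cO(-B)+\cO(-\Theta)=\cO(-B_1)$. Near $\supp D^*$ the $\rho_i$ alone must therefore generate $\cO(-B_1)$. On this neighbourhood we have a complex
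$$\cO(B)\xrightarrow{\ u\ }\cO^{n+1}\xrightarrow{\ \rho\ }\cO(s-B_1),$$
in which $u$ is a subbundle and $\rho$ is onto. Its middle cohomology is a bundle of rank $n-1$, so its $n$th Chern class is zero. That class is $(-1)^n\Phi(D^*)$, as required.

Call the resulting class $\beta_{\xi,b}$. Since $(y+2B_1-s)\Phi(y)=(y+B_1)^{n+1}-(s-B_1)^{n+1}$, we also have
\begin{equation}\label{extra}
(2B_1-s)\beta_{\xi,b}=B_{\xi,b}^{n+1}-(B_1)_{\xi,b}^{n+1}.
\end{equation}

The top cohomology of an irreducible projective variety is one-dimensional. Applying this to blow-ups of the closures of $Z$, $S$ and $S\times\A^1$, we get
\begin{equation}\label{points}
A_x^n\in\Q H^n,\qquad F_\xi^n\in\Q K^n,\qquad B_{\xi,b}^{n+1}=(-1)^nK'^{n+1}/\deg S.
\end{equation}

The divisors $A^*_{x,a}$ and $B_{\xi,b}$ can meet only if $a+b=x\cdot\xi$. Near their intersection, $H,K,A_1,B_1$ are absent, $A^*_{x,a}=A_x$, and $B_{\xi,b}=F_\xi$. The $q$ numbers $\int A_x^nB_{\xi,b}^n$ are equal, by the symmetry $z\mapsto z+b$ of $\overline U$. Their sum is $\int A_x^nF_\xi^n=q\mult_xZ$. Hence
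\begin{equation}\label{pairing}
\int\alpha_{x,a}\beta_{\xi,b}=
\begin{cases}\mult_xZ&\text{if }a+b=x\cdot\xi,\\0&\text{otherwise.}\end{cases}
\end{equation}

\subsection{Proof of Lemma \ref{key}}
Let $g(x,a)$ and $h(\xi,b)$ be rational numbers with $|h|\le1$ and $\sum_{\xi,b}h(\xi,b)=0$. Put
$$\alpha=\sum g(x,a)\alpha_{x,a},\qquad\beta=\sum h(\xi,b)\beta_{\xi,b},\qquad\Gamma=\sum_x\mult_x(Z)\max_a|g(x,a)|^2.$$
Write $A'[g]=\sum g(x,a)A'_{x,a}$, and similarly for the other divisors. We use the seminorm of Proposition \ref{norm} for $L_\varepsilon$. Below, $o(1)$ refers to $\varepsilon\to0$ with everything else fixed.

\emph{The class $\alpha$.} From the supports, $s\alpha=B_j\alpha=0$ and $K\alpha=K'\alpha=A_1\alpha$. By \eqref{rules}, each of $L\alpha$, $M\alpha$ and $A_1\alpha$ is $A'[g]$ times a form of degree $n$ in $A_1,A'$ with bounded coefficients. Properties (b) and (d), with \eqref{dominate} and \eqref{volumes}, bound their squared seminorms by $O(q\Gamma)+o(1)$.

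The rest of $L_\varepsilon\alpha$ consists of multiples of $\varepsilon A^*\alpha$ and $\varepsilon B\alpha$. We have $A^*\alpha=-A^*[g]A_1^n$. The class $B\alpha$ is a combination of the classes $B_{\xi,b}A_x^n$, so by \eqref{points} it equals $B[h']H^n$ for some function $h'$. By (b), (d) and \eqref{dominate}, these two classes have seminorm $O(\varepsilon^{-1/2})$ as $\varepsilon\to0$. After multiplication by $\varepsilon$ they contribute $o(1)$.

Distinct $\alpha_{x,a}$ have disjoint supports. By \eqref{rules}, $\alpha_{x,a}^2$ is $A'_{x,a}$ times a form of degree $2n-1$ in $A_1,A'$. So $|\int\alpha^2|\lesssim q\Gamma$, and (c) gives
\begin{equation}\label{alpha}
\|\alpha\|^2\lesssim q\Gamma+o(1).
\end{equation}

\emph{The class $\beta$.} From the supports, $K\beta=K'\beta=A_j\beta=0$. Since $\sum h=0$, the last identity in \eqref{points} gives $\sum h(\xi,b)B_{\xi,b}^{n+1}=0$. Thus \eqref{extra} becomes
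$$s\beta=2B_1\beta+B_1[h]B_1^n.$$
By \eqref{rules}, each of $L\beta$, $M\beta$ and $B_1\beta$ now has the form $B'[h]R+B_1[h]R'$. Here $R,R'$ are forms of degree $n$ in $s,B_1,B'$ with bounded coefficients. By (b), (d), \eqref{dominate} and \eqref{volumes}, their squared seminorms are
$$\lesssim q^{2n}\cdot q\cdot q^3\deg Z+o(1).$$
The terms $\varepsilon B^*\beta$ and $\varepsilon A\beta$ contribute $o(1)$ as before, because $B^*\beta=-B^*[h]\Phi(0)$ and $A\beta=A^*[g']K^n$ for some function $g'$.

Finally, $\Phi(0)-s^n$ is divisible by $B_1$. So \eqref{rules} and \eqref{extra} give
$$\beta_{\xi,b}^2=s^{n-1}B_{\xi,b}^{n+1}+B'_{\xi,b}R_1+(B_1)_{\xi,b}R_2,$$
where $R_1,R_2$ are forms of degree $2n-1$ in $s,B_1,B'$ with bounded coefficients. There are $O(q^{n+1})$ pairs $(\xi,b)$. By \eqref{points}, \eqref{volume} and \eqref{volumes},
$$\Big|\int\beta^2\Big|\lesssim q^{n+1}\int M^{2n}+q^{2n-1}\cdot q^3\deg Z\lesssim q^{2n+2}\deg Z.$$
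Hence (c) gives
\begin{equation}\label{beta}
\|\beta\|^2\lesssim q^{2n+4}\deg Z+o(1).
\end{equation}

\emph{Conclusion.} Combine (a) with \eqref{pairing}, \eqref{alpha} and \eqref{beta}, and let $\varepsilon\to0$. We find
$$\Big|\sum_{x,\xi}\mult_x(Z)\sum_{a+b=x\cdot\xi}g(x,a)h(\xi,b)\Big|^2\lesssim q^{2n+5}\,\Gamma\deg Z.$$
By density, and by separating real and imaginary parts, this holds for complex $g$ and $h$ as well. Take $g(x,a)=g(x)\chi(a)$ and $h(\xi,b)=f(\xi)\chi(b)$. The inner sum is then $qg(x)f(\xi)\chi(x\cdot\xi)$. Therefore
$$\Big|\sum_x\mult_x(Z)g(x)(fd\sigma)^\vee(x)\Big|^2\lesssim q^3\deg Z\sum_x\mult_x(Z)|g(x)|^2.$$
Choosing $g=\overline{(fd\sigma)^\vee}$ proves the lemma. \qed

\section{Proof of the mean value estimate (Theorem \ref{dirichlet})}
Let $p_j(F)$ be the sum of the $j$th powers of the roots of $F$. Since the characteristic exceeds $d$, the logarithm identifies the group in Section 2.3 with $\F_q^d$. Its characters are
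$$\omega_x(F)=\chi\big(x_1p_1(F)+\dots+x_dp_d(F)\big),\qquad x\in\F_q^d.$$
Let $S$ be the image of the monic polynomials of degree $n$ under $(p_1,\dots,p_d)$. By Newton's identities, $S$ is the graph of a polynomial map in the first $n$ coordinates, and $F\mapsto(p_1,\dots,p_n)$ is an isomorphism. Thus $S$ is smooth and irreducible, of degree at most $d^n$.

We check that $S$ is curved. Let $v\ne0$ and $P(t)=\sum_{j=1}^dv_jt^j$, so that $P'\ne0$. The corresponding linear function on $S$ is $F\mapsto\sum_{F(\lambda)=0}P(\lambda)$. At a squarefree $F$, its derivative in the direction of a polynomial $G$ of degree less than $n$ is
$$-\sum_{F(\lambda)=0}\frac{P'(\lambda)G(\lambda)}{F'(\lambda)}=\operatorname{Res}_{t=\infty}\frac{P'G}{F}\,dt.$$
The right side is polynomial in the coefficients of $F$, so it gives the derivative at every $F$. It vanishes for all $G$ exactly when $F$ divides $P'$. Only finitely many monic $F$ do so.

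Let $D(\omega)=\sum a_F\omega(F)$ and $r_0=2d/n$. Regarding $a_F$ as a function $f$ on $S(\F_q)$, we have $D(\omega_x)=N(fd\sigma)^\vee(x)$. Theorem \ref{main} gives
$$\sum_\omega|D(\omega)|^{r_0}\lessapprox N^{r_0}=TN^{r_0/2}.$$
For $r\le r_0$, H\"older's inequality now gives the bound $TN^{r/2}$. For $r\ge r_0$, the inequality $|D(\omega)|\le N$ gives the bound $N^r$. This completes the proof. \qed

\end{document}
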